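\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\tr}{\operatorname{tr}}

\title{Seiberg-Witten Invariants and Einstein Metrics on Infinitely Many Homeomorphic 4-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that infinitely many pairwise non-diffeomorphic smooth structures on $\CP\#7\CPb$ admit Einstein metrics. The examples are fillings of the cusps of one complex hyperbolic surface, taken with its non-complex orientation. The metrics come from a gluing construction involving the Ooguri-Vafa metric. The smooth structures are distinguished by their Seiberg-Witten invariants, which we compute from an explicit symplectic form on the cusped manifold and the product formula of Morgan-Mrowka-Szab\'o.
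\end{abstract}

\section{Introduction}
An Einstein metric is a Riemannian metric $g$ solving
\begin{equation*}
Ric_g=\lambda g
\end{equation*}
for a constant $\lambda$. On a closed oriented 4-manifold, such a metric forces the Hitchin-Thorpe inequality $2\chi\ge 3|\sigma|$ between the Euler characteristic and the signature \cite{Besse}. This inequality only sees the homotopy type, but Seiberg-Witten theory gives obstructions that see the smooth structure. The first ones are due to LeBrun \cite{LeBrun96}, and Kotschick \cite{Kotschick98} found homeomorphic pairs in which only one member is Einstein. Obstructions of the same kind hold for finite volume manifolds with cusps. Xu \cite{Xu} obtained them for complements of tori, using a method of Biquard \cite{Biquard97}.

A topological 4-manifold often has infinitely many smooth structures, so these results raise a basic question. Does the Einstein condition select only finitely many of them? For K\"ahler-Einstein metrics with $\lambda<0$ it does, because surfaces of general type with given Chern numbers form a bounded family. The finite number can be arbitrarily large \cite{BK}.

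\begin{theorem}[Braungardt-Kotschick]
For each $k$ there is a closed simply connected topological 4-manifold having at least $k$ smooth structures that admit Einstein metrics, and infinitely many that do not.
\end{theorem}

To our knowledge, no earlier construction gives infinitely many. The Dehn fillings of Anderson \cite{Anderson06} and Bamler \cite{Bamler} and the branched covers of Fine-Premoselli \cite{FP} range over infinitely many homotopy types. The same is true of the recent positive Einstein manifolds of Ozuch \cite{Ozuch} and Li-Sun \cite{LiSun}. Our main theorem answers the question in the negative.

\begin{theorem}\label{Main}
There are smooth 4-manifolds $M_n$, $n\ge1$, all homeomorphic to $\CP\#7\CPb$, with the following properties.
\begin{enumerate}
\item For all large $n$, $M_n$ admits a metric with $Ric_g=-6g$.
\item Some Seiberg-Witten invariant of $M_n$ equals $\pm n^2(4n+1)$.
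\end{enumerate}
In particular, infinitely many pairwise non-diffeomorphic smooth structures on $\CP\#7\CPb$ admit Einstein metrics.
\end{theorem}

\begin{remark}
The first exotic $\CP\#7\CPb$ was found by Park \cite{Park}, and the first infinite family by Fintushel-Stern \cite{FS}. R\u{a}sdeaconu-\c{S}uvaina \cite{RS} showed that one exotic structure on this manifold is K\"ahler-Einstein and that infinitely many admit no Einstein metric. So existence and nonexistence both occur infinitely often within one homeomorphism type.
\end{remark}

Each of our metrics has a free isometric involution, which gives definite examples as well.

\begin{corollary}\label{Definite}
There is a closed topological 4-manifold with fundamental group $\Z/2$ and definite intersection form of rank 3 on which infinitely many smooth structures admit Einstein metrics.
\end{corollary}

We now outline the proof. The starting point is Hirzebruch's finite volume complex hyperbolic surface $N$, with its orientation reversed. Di Cerbo-Golla \cite{DG} showed that Anderson's theorem fails for the usual compactification of complex hyperbolic cusps by tori. We instead close each cusp by a neighborhood of a nodal elliptic fiber. This filling depends on a slope, and $M_n$ is a double cover of a suitable filling (Section \ref{Fillings}).

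For long slopes we find an approximate Einstein metric by joining the cusp to the Ooguri-Vafa metric through a cohomogeneity one solution (Section \ref{Approx}). The use of the Ooguri-Vafa metric in gluing goes back to Gross-Wilson \cite{GW}; for a different, K\"ahler, way of closing complex hyperbolic cusps, see Fu-Hein-Jiang \cite{FHJ}. The linear theory rests on the negativity of the self-dual part $R_+$ of the curvature operator, whose role in rigidity was found by Fine-Krasnov-Singer \cite{FKS}. At the core of the filling $R_+$ acquires a kernel, as Biquard's obstruction \cite{Biquard13} suggests it must. Sections \ref{Estimates} and \ref{Einstein} deal with this degeneration.

In Section \ref{SW} we write down a symplectic form on a double cover of $N$ and extend it over one filling. The other fillings are torus surgeries on this one, and we compute their invariants in the manner of Szab\'o \cite{Szabo} and Fintushel-Park-Stern \cite{FPS}. Symplectic manifolds related to real hyperbolic geometry were recently constructed by Lin-Martelli \cite{LM}.

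\section{Fillings of Hirzebruch's Surface}\label{Fillings}
In this section we define the manifolds $M_n$. Let $e_0,e_1,e_2,e_3$ be the basis $1,i,j,k$ of the quaternions $\mathbb H$. Let $J$ be the complex structure given by right multiplication by $(i+j+k)/\sqrt3$. Put
\begin{equation*}
d_a=\sqrt3\,Je_a,\qquad V_a=\R e_a+\R d_a,\qquad \zeta=\tfrac12(1+i+j+k),\qquad \Lambda=\Z^4\cup(\zeta+\Z^4).
\end{equation*}
Since $j=\zeta^2-i\zeta$ and $k=\zeta+i\zeta^2$, the Hurwitz lattice $\Lambda$ is a free right $\Z[\zeta]$-module on $1$ and $i\zeta$. In the corresponding complex coordinates, the four lines $V_a$ are $w=0$, $z=0$, $w=\zeta z$ and $w=z$.

Let $X$ be the blow-up of the abelian surface $\mathbb H/2\pi\Lambda$ at the origin. The lines $V_a$ give four disjoint elliptic curves $D_a\subset X$ of self-intersection $-1$. We use the following result from \cite{Hirzebruch,Holzapfel}.

\begin{theorem}[Hirzebruch, Holzapfel]
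The complement $N=X-\bigcup D_a$ carries a complete finite volume complex hyperbolic metric, and $X$ is its toroidal compactification.
\end{theorem}

The map $-1$ induces a holomorphic isometry $\iota$ of $N$ preserving each cusp. We write $\tilde X,\tilde N,\tilde D_a$ for the double covers defined by $\Z^4\subset\Lambda$. Each $\tilde D_a$ is connected, and $e_a,d_a$ is a basis of $H_1(\tilde D_a)$. \emph{From now on all these 4-manifolds have the orientation opposite to the complex one.} Thus
\begin{equation*}
\chi(X)=\sigma(X)=D_a^2=1,\qquad \chi(\tilde X)=\sigma(\tilde X)=\tilde D_a^2=2.
\end{equation*}

Let $D$ be an embedded torus of self-intersection $k>0$, and let $\mu\in H_1(D)$ be a primitive class, which we call a slope. Let $B$ be the solid torus with boundary $D$ and meridian $\mu$. We replace a tubular neighborhood of $D$ by an oriented manifold $F$ with a circle action and quotient $B$. The action extends the one on the normal circle bundle of $D$. It is free apart from $k$ fixed points, each modeled on $(z,w)\mapsto(e^{it}z,e^{-it}w)$. A small sphere around such a point also bounds the disk bundle of Euler number $+1$. So the Euler numbers add up correctly, and $F$ exists.

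The result depends only on $\mu$. Indeed, once the positions of the fixed points are matched, two extensions of the circle bundle differ by an element of $H^2(B,\partial B)\cong\Z$. Sliding one fixed point around the core of $B$ changes this element by a generator.

The manifold $F$ retracts to the preimage of a core circle through the fixed points, which is a cycle of $k$ spheres as in a Kodaira fiber $I_k$. So $\chi(F)=k$ and $\sigma(F)=1-k$. The map $\pi_1(\partial F)\to\pi_1(F)=\Z$ is onto, and its kernel is generated by the circle fiber and a lift of $\mu$.

Given slopes $\mu=(\mu_0,\dots,\mu_3)$, we write $N(\mu)$ or $\tilde N(\mu)$ for the closed manifold obtained by filling all four cusps in this way. Then
\begin{equation*}
\pi_1N(\mu)=\Lambda/\langle\mu_a\rangle,\qquad \pi_1\tilde N(\mu)=\Z^4/\langle\mu_a\rangle,
\end{equation*}
and $(\chi,\sigma)$ equals $(5,-3)$ and $(10,-6)$ respectively. Define $M_n=\tilde N(\mu)$, where $\mu_a=p_ae_a+q_ad_a$ and
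\begin{equation}\label{slopes}
(p_a,q_a)_{a=0,1,2,3}=(4n,1),\quad(-2,4n+1),\quad(n-1,n),\quad(-n-1,n).
\end{equation}

\begin{lemma}\label{Topology}
The manifold $M_n$ is homeomorphic to $\CP\#7\CPb$, and it is an unbranched double cover of $N(\mu)$.
\end{lemma}
\begin{proof}
The matrix of $\sqrt3J$ is skew, with off-diagonal entries $\pm1$ and determinant $9$. Expanding in principal minors gives
\begin{equation*}
\det(\mu_0,\dots,\mu_3)=(p_0p_1+q_0q_1)(p_2p_3+q_2q_3)+(p_0q_1+q_0p_1)(p_2q_3+q_2p_3)+8q_0q_1q_2q_3 .
\end{equation*}
For \eqref{slopes} this is $(1-4n)-2n(16n^2+4n-2)+8n^2(4n+1)=1$. So $M_n$ is simply connected. Its intersection form is odd because $\sigma=-6$, and Freedman's theorem \cite{Freedman} gives the homeomorphism type.

In each pair, $p_a$ and $q_a$ are coprime and of opposite parity. So $\mu_a$ is also primitive in $H_1(D_a)=\Z e_a+\Z\frac12(e_a+d_a)$. The cover $\tilde N\to N$ then extends over the fillings, by doubly covering the core of each solid torus.
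\end{proof}

\section{Approximating Metrics}\label{Approx}
In this section we construct approximate Einstein metrics on $N(\mu)$ when the four slopes are long and of comparable lengths. We write $R_+=W_++s/12$ for the block of the curvature operator acting on $\Lambda^+$. With our orientation and the normalization $Ric=-6g$, the manifold $N$ has $R_+=-2$. Its cusps are quotients of
\begin{equation}\label{cusp}
dt^2+e^{2t}(dx^2+dy^2)+4e^{4t}\theta^2,\qquad d\theta=dx\wedge dy,
\end{equation}
where $dx,dy,\theta$ is an invariant coframe on the Heisenberg group, and $t\to-\infty$ at the cusp.

\subsection{A cohomogeneity one metric}
For functions $A,H$ of $r>0$, consider
\begin{equation}\label{model}
g_*=H\left(A^4dr^2+A^2r^2dy^2+A^2dx^2\right)+H^{-1}\theta^2 .
\end{equation}

\begin{proposition}\label{Model}
There is a metric \eqref{model} on an interval $0<r<r_{\max}$, with $Ric=-6g_*$ and $R_+<0$, which has the following asymptotics.
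\begin{enumerate}
\item For some $h_0\in\R$, as $r\to0$ we have $A=1+O(r^2|\log r|)$ and $H=h_0-\log r+O(r^2\log^2r)$, with the corresponding estimates for all derivatives in $\log r$. The eigenvalues of $R_+$ tend to $0,-3,-3$, and the first belongs to the self-dual part of $dr\wedge dy$.
\item As $r\to r_{\max}$ the arclength $t$ tends to $\infty$. After rescaling $x,y,\theta$ by constants, $g_*$ differs from \eqref{cusp} by $O(e^{-4t})$ together with all derivatives.
\end{enumerate}
\end{proposition}

\begin{proof}
Let a prime denote the derivative in $\tau=\log r$. The metric has the form $v^2d\tau^2+a^2dx^2+b^2dy^2+c^2\theta^2$ with $v=abc$. Set $U=6v^2=6HA^4e^{2\tau}$. The Einstein equations are
\begin{equation*}
(\log a)''=(\log b)''=U-\tfrac12c^4,\qquad (\log c)''=U+\tfrac12c^4,\qquad \frac{a'b'}{ab}+\frac{b'c'}{bc}+\frac{c'a'}{ca}=U-\tfrac14c^4 .
\end{equation*}
They hold provided that
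\begin{equation}\label{ode}
A'=\alpha A,\qquad \alpha'=2U,\qquad H'=-1-2\beta H,\qquad \beta'=U-\beta/H,
\end{equation}
and that, with $\gamma=\beta+1/H$,
\begin{equation}\label{constraint}
U=\alpha^2+\alpha-\beta\gamma .
\end{equation}
Integrate \eqref{ode} from $\tau=-\infty$ by Picard iteration. For each $h_0$ this gives a solution with the expansions in (1) and with $\alpha,\beta=O(|\tau|e^{2\tau})$, depending continuously on $h_0$. The difference of the two sides of \eqref{constraint} is constant along \eqref{ode}, so it vanishes. The equations also give $0<\beta<\alpha/2$.

We look for a solution that stays in the strip
\begin{equation}\label{strip}
\alpha<\gamma<\alpha+\tfrac12 .
\end{equation}
Every solution starts there. In the strip, \eqref{constraint} gives $U\ge\frac12\alpha^2+\frac34\alpha$, and $\frac12\alpha<1/H<\alpha+\frac12$. So a solution which never leaves continues until $\alpha\to\infty$. We compute
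\begin{equation*}
(\alpha-\gamma)'=\alpha^2+\alpha-\gamma^2 .
\end{equation*}
This equals $\alpha$ on the side $\gamma=\alpha$ and $-\frac14$ on the other side. Hence the values of $h_0$ for which the first exit is through a given side form an open set.

Both sets are nonempty. While a solution is in the strip and $\alpha\le1$, we have $\log A=\int\alpha\,d\alpha/2U\le\frac23\alpha$. So $A\le2$ and $\int(A-1)\,d\tau\le C$. Moreover $H\ge\frac23$ and $U\le2$, so $\tau\le0$. Since $(HA+\tau)'\ge1-A$, we get $2H\ge h_0-C$. For large $h_0$ this gives $\gamma<\frac12\alpha+\frac14$, and the solution exits through $\gamma=\alpha$ before $\alpha=\frac12$. On the other hand $H\le h_0-\tau$, so
\begin{equation*}
\alpha H\le\tfrac43UH\le C(h_0-\tau)^2e^{2\tau}\le Ce^{2h_0}.
\end{equation*}
For very negative $h_0$ this keeps $\alpha$ below both $1$ and $1/H$, so the solution exits through the other side. By connectedness, some $h_0$ gives a solution that never exits. We fix it.

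In the natural frame, the connection forms of $\Lambda^+$ are multiples of $a\,dx$, $b\,dy$ and $c\,\theta$, with coefficients
\begin{equation*}
v^{-1}\left(\frac{a'}a+\frac{c^2}2,\ \frac{b'}b+\frac{c^2}2,\ \frac{c'}c-\frac{c^2}2\right)=v^{-1}(\alpha-\beta,\ \alpha-\beta+1,\ \beta).
\end{equation*}
The curvature of $\Lambda^+$ is self-dual, so it can be read off from its components tangent to the slices. We find that $R_+$ is diagonal. On the self-dual parts of $dr\wedge dx$, $dr\wedge dy$ and $dr\wedge\theta$, the eigenvalues of $-v^2R_+$ are
\begin{equation*}
\beta(\alpha-\beta+1),\qquad \beta(\alpha-\beta),\qquad (\alpha-\beta)(\alpha-\beta+1)-\beta/H .
\end{equation*}
These are positive, since $\beta<\alpha-\beta$ and $1/H<\alpha-\beta+1$. As $\tau\to-\infty$ we have $\alpha/U\to1$ and $\beta/U\to\frac12$, which completes (1).

As $\alpha\to\infty$, \eqref{strip} gives $1/H=\alpha-\beta+O(1)$ and $U=\alpha(\alpha-\beta)+O(\alpha)$. Hence $d\beta/d\alpha=\frac12-\frac\beta{2\alpha}+O(\alpha^{-1})$, and so $\beta=\alpha/3+O(1)$ and $v=\alpha/3+O(1)$. Since $dt=v\,d\tau$, it follows that $\alpha$ is comparable to $e^{4t}$. The $t$-derivatives of $\log a,\log b,\log c$ are $1,1,2$ up to $O(e^{-4t})$, and $c/ab\to2$. This proves (2), with the higher derivatives estimated from the equations.
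\end{proof}

\subsection{The Ooguri-Vafa metric}
Fix a cusp of $N$, with slope $\mu_a$. Choose orthogonal linear coordinates on its base torus so that $\mu_a$ is the translation $(x,y)\mapsto(x,y+2\pi)$. We can scale $x$ and shift $t$ so that the cusp metric is the limiting metric in Proposition \ref{Model}(2). A fixed cross-section of the cusp then lies at $t=t_0$, with $e^{t_0}\asymp|\mu_a|$. The lattice has a second generator $(x,y)\mapsto(x+\eps,y+y_0)$, where
\begin{equation*}
\eps\asymp|\mu_a|^{-2}.
\end{equation*}
The circle bundle has degree one, so $\theta$ has period $2\pi\eps$ on the fibers. Put $\ell=|\log\eps|$. The four values of $\eps$ are comparable, and we do not distinguish them in estimates. Constants implicit in $\lesssim$ and $\asymp$ are independent of $\eps$.

Regard $(r,y,x)$ as cylindrical coordinates on $\R^3$. The holonomy of $\theta$ around the $y$-circles makes one full turn as $x$ increases by $\eps$. We choose the origin so that it is $-1$ at $x=0$. After composing with a deck transformation and shifting $y$, the involution $\iota$ then acts by $(x,y)\mapsto(-x,-y)$ and preserves $\theta$. In terms of the Bessel functions $K_0,K_1$, define
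\begin{align*}
H_\eps&=h_0-\log r+2\sum_{m\ge1}K_0(2\pi mr/\eps)\cos(2\pi mx/\eps),\\
\theta_\eps&=\theta+2r\sum_{m\ge1}K_1(2\pi mr/\eps)\sin(2\pi mx/\eps)\,dy .
\end{align*}
The function $H_\eps$ is harmonic, with poles at the points $x\in\eps\Z$ of the axis. If $\dd$ is the Euclidean distance to the poles, then $H_\eps-\eps/2\dd$ is regular near them. We have $d\theta_\eps=*dH_\eps$. For $0<x<\eps$, the coefficient of $dy$ in $\theta_\eps-\theta$ tends to $\eps/2-x$ as $r\to0$. So $\theta_\eps$ has trivial holonomy around the axis. For a small fixed $r_0$, the Gibbons-Hawking metric
\begin{equation*}
g_\eps=H_\eps(dr^2+r^2dy^2+dx^2)+H_\eps^{-1}\theta_\eps^2
\end{equation*}
therefore extends smoothly to a copy $\mathcal C=\{r\le r_0\}$ of the filling $F$, with one fixed point. This is the Ooguri-Vafa metric \cite{OV,GW}, except that the period is a screw motion. We call $\mathcal C$ the core.

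The bundle $\Lambda^+$ of $g_\eps$ is flat, with local parallel sections $\theta_\eps\wedge dx_i-H_\eps{*dx_i}$, where $x_i$ are linear coordinates on $\R^3$. Let $\omega_x$ be the unit section corresponding to the axis. It is globally defined on $\mathcal C$, and $\iota^*\omega_x=-\omega_x$.

On the cover of $\mathcal C$ that unwraps $x$, the fiber rotations and the lifts of the rotations about the axis generate a 2-torus $\T$ of isometries. It is normalized by the deck group and by $\iota$. Averaging over $\T$ thus defines a projection $P$ on tensors on $\mathcal C$. The same definition applies in the rest of the cusp.

\subsection{The glued metric}
Define $g$ on $N(\mu)$ as follows. It equals $g_\eps$ where $r\le\eps\ell^2$. It equals $g_*$ where $r\ge2\eps\ell^2$ and $t\le t_0-1$. It is the complex hyperbolic metric on the rest of $N$ beyond $t=t_0$. We interpolate using cutoff functions of $\log r$ and of $t$. The metric $g$ is $\iota$-invariant, and it is $\T$-invariant in each filled cusp.

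On $\mathcal C$ we have
\begin{equation}\label{Hbounds}
H_\eps\asymp|\log(r+\eps)|+\eps/\dd,\qquad \dd^k|\nabla^kH_\eps|\lesssim1+\eps/\dd\quad(k\ge1),
\end{equation}
where the derivatives are Euclidean. Near the fixed point, $\ell\eps^{-2}g_\eps$ converges smoothly to the Taub-NUT metric. Choose a smooth function $\rho>0$, with the same symmetries as $g$, such that
\begin{equation*}
\rho^2\asymp H_\eps\dd^2+\eps^2/\ell\ \text{ on the cores},\qquad \rho\asymp1\ \text{ elsewhere},\qquad |\nabla^k\rho|\lesssim\rho^{1-k}.
\end{equation*}
The volume form of $g_\eps$ is $H_\eps\,d^3x\wedge\theta_\eps$. Together with \eqref{Hbounds} and Proposition \ref{Model}, this gives
\begin{equation}\label{geometry}
|\nabla^kRm_g|\lesssim\rho^{-2-k},\qquad Vol\,B(p,\rho(p))\gtrsim\rho(p)^2\eps^2/\ell,\qquad \int_{\mathcal C}\rho^{-2}\lesssim\eps^2\ell,\qquad Vol(g)\lesssim1 .
\end{equation}

We measure tensors in scale invariant norms, $\|h\|_{C^k}=\sum_{j\le k}\sup\rho^j|\nabla^jh|$, and similarly for $C^{k,1/2}$. Pulling back by the exponential map to balls of radius comparable to $\rho$ gives Schauder estimates with uniform constants. The projection $P$ is bounded in these norms and is orthogonal in $L^2$.

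The Bessel series are smaller than any power of $\eps$ where $r\ge\eps\ell^2$. So Proposition \ref{Model}(1) gives
\begin{equation}\label{close}
\rho^k|\nabla^k(g-g_\eps)|\lesssim\rho^2\quad\text{on }\mathcal C .
\end{equation}
The error $E=Ric_g+6g$ is supported in two regions of each cusp, and
\begin{equation}\label{error}
\rho^k|\nabla^kE|\lesssim1\ \text{ where } r\le2\eps\ell^2,\qquad |\nabla^kE|\lesssim\eps^2\ \text{ where } t_0-1\le t\le t_0 .
\end{equation}
Finally, $R_+$ is bounded where $r\le2\eps\ell^2$ and negative elsewhere. It is uniformly negative outside the regions $r\le r_0/2$.

\section{A Priori Estimates on Anti-Self-Dual Forms}\label{Estimates}
In this section we prove the estimates needed to invert the Einstein operator $L=\nabla^*\nabla-2\mathring R$. Write a symmetric 2-tensor as $h^\circ+h^{tr}$, its trace-free and pure trace parts. We identify trace-free tensors isometrically with $\Lambda^-\otimes\Lambda^+$, and view them as anti-self-dual forms with values in $\Lambda^+$.

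Up to terms involving the trace-free Ricci tensor, $\mathring R$ acts on this bundle as $W_++W_--s/12$, and the twisted Hodge Laplacian is $\nabla^*\nabla-2W_-+s/3$. So on a closed manifold
\begin{equation}\label{Weitz}
\int\langle Lh,h\rangle=\int2|d^\nabla h^\circ|^2-2\langle R_+h^\circ,h^\circ\rangle+|\nabla h^{tr}|^2+12|h^{tr}|^2+O\left(|Ric+6g|\,|h|^2\right).
\end{equation}
Compare \cite{FKS,BO}. Away from the cores the second term is coercive. On the cores we have to use the first. There we write a trace-free tensor as $h=\eta\otimes\omega_x+h_\perp$, where $h_\perp$ takes values in $\omega_x^\perp$.

\begin{lemma}\label{Hardy}
Fix $\delta\in(0,1)$ and let $w=(r^2+\eps^2)^\delta$. If $r_0$ and then $\eps$ are small enough, the following estimates hold on $(\mathcal C,g_\eps)$, for functions $u$ and $\iota$-invariant sections $h$ of $\Lambda^-\otimes\Lambda^+$ supported in $r<r_0$:
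\begin{align}
\int w\rho^{-2}u^2&\lesssim\int w|\nabla u|^2,\label{HardyA}\\
\int w\left(|\nabla h|^2+\rho^{-2}|h|^2\right)&\lesssim\int w\left(|d^\nabla h|^2+\rho^{-2}|(1-P)h_\perp|^2\right).\label{HardyB}
\end{align}
\end{lemma}

\begin{proof}
We drop the subscript $\eps$ from $H$ and $\theta$, and let $K$ be the fiber Killing field with $\theta(K)=1$.

In the flat metric, $\Delta w\gtrsim w/(r^2+\eps^2)$ and $|\nabla w|^2\lesssim w^2/(r^2+\eps^2)$. Integrating $u^2\Delta w$ by parts, and using the three-dimensional Hardy inequality near the pole, we get on the base
\begin{equation}\label{flatHardy}
\int w\,\dd^{-2}u^2\,d^3x\lesssim\int w|\nabla u|^2\,d^3x .
\end{equation}
Apply this to the root mean square of $u$ over the fibers. Since $H\rho^{-2}\lesssim\dd^{-2}$, we obtain \eqref{HardyA}.

For \eqref{HardyB}, note that a $K$-invariant anti-self-dual form is $\eta=\theta\wedge\phi+H{*\phi}$ for a 1-form $\phi$ on the base. In terms of Euclidean norms of $\phi$,
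\begin{equation}\label{reduction}
|\eta|^2=2|\phi|^2,\qquad H|d\eta|^2=|d\phi|^2+\left(\operatorname{div}\phi+2\langle d\log H,\phi\rangle\right)^2 .
\end{equation}
Let $R$ be a large constant. We treat two kinds of support separately.

\emph{Step 1: $h$ is supported where $\dd\ge R\eps/\ell$.} By \eqref{Hbounds}, in this region $H\dd\gtrsim R\eps$ and
\begin{equation}\label{slow}
\dd\,|d\log H|\lesssim R^{-1}+|\log r_0|^{-1}.
\end{equation}
The fiber average of $h$ and the remainder are orthogonal for all the integrals involved, so we may estimate them separately.

If $h$ has fiber average zero, then $\int|\mathcal L_Kh|^2\ge\eps^{-2}\int|h|^2$ on each fiber. Since $|K|^2=1/H$ and $|\nabla K|\lesssim1/(H\dd)$, this gives $\int w|\nabla h|^2\gtrsim R^2\int w\rho^{-2}|h|^2$. The Weitzenb\"ock formula applied to $w^{1/2}h$ gives
\begin{equation*}
\int w|\nabla h|^2\lesssim\int w\left(|d^\nabla h|^2+\rho^{-2}|h|^2\right).
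\end{equation*}
For large $R$ the last term is absorbed.

If $h$ is $K$-invariant, its components in a parallel frame of $\Lambda^+$ correspond to three 1-forms $\phi$ on $\R^3$. The function $w$ is a Muckenhoupt $A_2$ weight, with constant independent of $\eps$ by scaling. The Riesz transforms are bounded on $L^2(w)$ \cite{CF}, so for compactly supported $\phi$
\begin{equation*}
\int w|\nabla\phi|^2\,d^3x\lesssim\int w\left(|d\phi|^2+|\operatorname{div}\phi|^2\right)d^3x .
\end{equation*}
Cut off over a long interval in $x$, sum over the three components, and divide by the number of periods. This gives the same inequality on the quotient. By \eqref{flatHardy} and \eqref{slow}, the terms of size $|d\log H||\phi|$ in \eqref{reduction} and in $\nabla h$ can be absorbed. So \eqref{HardyB} holds in this case too, with a constant independent of large $R$.

\emph{Step 2: $h$ is supported where $\dd\le R^2\eps/\ell$.} After rescaling, this region converges to a compact subset of the Taub-NUT space, whose potential is $H=1+1/(2|x|)$ on $\R^3$. Also $w/\eps^{2\delta}\to1$ there. So it suffices to prove \eqref{HardyB} on the Taub-NUT space with $w=1$, for all compactly supported $\iota$-invariant $h$. The resulting constant does not depend on $R$.

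The Hardy inequality and the Weitzenb\"ock formula give
\begin{equation*}
\int|\nabla h|^2+\rho^{-2}|h|^2\lesssim\int|d^\nabla h|^2+\rho^{-3}|h|^2 .
\end{equation*}
The last term is compact with respect to the left side. So if \eqref{HardyB} fails, there is a nonzero $\iota$-invariant $h$ with $\nabla h,\,h/\rho\in L^2$, $d^\nabla h=0$ and $Ph_\perp=h_\perp$.

Let $\eta$ be a component of $h$. Following Hitchin \cite{Hitchin}, consider $\mathcal L_K\eta=d(i_K\eta)$, which is anti-self-dual and in $L^2$. For a cutoff function $\chi$ with $|d\chi|\lesssim1/\rho$,
\begin{equation*}
\int\chi|\mathcal L_K\eta|^2=\left|\int d\chi\wedge i_K\eta\wedge\mathcal L_K\eta\right| .
\end{equation*}
Since $K$ is bounded, the right side tends to zero as $\chi\to1$. So $\eta$ is $K$-invariant. By \eqref{reduction}, $\phi=df$, where $f$ is bounded near the origin and $Hf$ is harmonic on $\R^3-\{0\}$. Expand $Hf$ in spherical harmonics. The condition $\eta/\rho\in L^2$ excludes all growing terms, so $f$ is a combination of $1$ and $1/H$. Thus $\eta$ is a multiple of $dK^\flat$, and $h=dK^\flat\otimes\omega$ with $\omega$ parallel.

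The form $dK^\flat$ is invariant under $\T$ and $\iota$. The torus $\T$ rotates $\omega_x^\perp$, so $Ph_\perp=0$ and hence $h_\perp=0$. Finally $\iota$ reverses $\omega_x$, so $h=0$. This is a contradiction.

\emph{Step 3.} Choose functions $\chi_1,\chi_2$ of $\log\dd$, supported in the two regions above, with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\lesssim(\rho\log R)^{-1}$. Apply the two estimates to $\chi_1h$ and $\chi_2h$ and add. The error is $O((\log R)^{-2})\int w\rho^{-2}|h|^2$, which is absorbed for large $R$.
\end{proof}

We use the lemma with $\delta=\frac1{10}$ and $\delta=\frac12$. For a metric $g'$ near $g_\eps$, we identify the bundles $\Lambda^\pm$ of the two metrics by means of $(g_\eps^{-1}g')^{1/2}$. The left side of \eqref{HardyB} controls a full derivative. So the lemma remains true for $\iota$-invariant metrics that are sufficiently $C^1$-close to $g_\eps$. In view of \eqref{close}, we now fix $r_0$ so small that this applies to $g$ and to its small perturbations. Then \eqref{HardyA} implies that for every function $u$ on $N(\mu)$,
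\begin{equation}\label{scalar}
\eps^{1/5}\int\rho^{-2}u^2\lesssim\int|\nabla u|^2+u^2 .
\end{equation}

\section{The Einstein Equations on the Fillings}\label{Einstein}
This section is devoted to the existence part of Theorem \ref{Main}.

\begin{theorem}\label{Existence}
Fix $C_0\ge1$. If the slopes satisfy $|\mu_a|\le C_0|\mu_b|$ for all $a,b$ and are sufficiently long, then $N(\mu)$ admits a metric with $Ric=-6g$.
\end{theorem}

Throughout, we work with $\iota$-invariant tensors. This symmetry stops the Taub-NUT bubble from moving along the axis, but one transverse translation survives as an approximate kernel of $L$. We first suppress it by a penalty term, and show that the penalty changes the equation only negligibly. For the improved metric, the negativity of $R_+$ controls this translation, and the penalty can be dropped.

Let $\mathcal B_gh=\delta_gh+\frac12d\tr_gh$ be the Bianchi operator, and put
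\begin{equation*}
\Phi_g(h)=2\left(Ric_{g+h}+6(g+h)+\delta^*_{g+h}\mathcal B_gh\right)=2E+Lh+Q(h).
\end{equation*}
The terms of $Q$ have the form $E*h$, $h*\nabla^2h$, $\nabla h*\nabla h$ and $Rm*h*h$, with coefficients depending smoothly on $h$. We say that a tensor is $O(\eps^\infty)$ if each of its $C^k$ norms is $O(\eps^m)$ for every $m$.

\begin{proposition}\label{Improved}
There is an $\iota$-invariant metric $g'$ with $\|g'-g\|_{C^k}\lesssim\eps^{3/4}$ for each $k$, and with $Ric_{g'}+6g'=O(\eps^\infty)$.
\end{proposition}

\begin{proof}
Let $\chi(r)$ be a cutoff function equal to $1$ on the cores and supported where $r\le2r_0$. Set
\begin{equation*}
\hat L=L+\chi\rho^{-2}(1-P).
\end{equation*}
Apply \eqref{HardyB} with $\delta=\frac1{10}$ to $h^\circ$, cut off between $r_0/2$ and $r_0$. The cutoff error lies where $R_+$ is uniformly negative. Apply \eqref{scalar} to the trace. Then \eqref{Weitz} gives
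\begin{equation}\label{coercive}
\int\langle\hat Lh,h\rangle\gtrsim\eps^{1/5}\int\rho^{-2}|h|^2 .
\end{equation}
Here we absorbed the contributions of $E$, and of $R_+$ on $r\le2\eps\ell^2$, which are $O(\eps^2\ell^5)\int\rho^{-2}|h|^2$. In particular the self-adjoint operator $\hat L$ is invertible.

Consider the norms
\begin{equation*}
\|h\|=\|h\|_{C^{2,1/2}}+\eps^{-1}\left(\|h/\rho\|_{L^2}+\|\nabla h\|_{L^2}\right),\qquad \|f\|_*=\|\rho^2f\|_{C^{0,1/2}}+\eps^{-1}\|\rho f\|_{L^2}.
\end{equation*}
By \eqref{coercive} and integration by parts, the $L^2$ terms in $\|h\|$ are $\lesssim\eps^{-1/5}\|\hat Lh\|_*$. For any small fixed $\nu$, averaging over balls of radius $\nu\rho$ and using \eqref{geometry} with volume comparison gives
\begin{equation*}
\|h\|_{C^0}\le C\nu\|h\|_{C^1}+C_\nu\,\ell^{1/2}\eps^{-1}\|h/\rho\|_{L^2}.
\end{equation*}
Together with the Schauder estimate, this yields
\begin{equation}\label{inverse}
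\|h\|\lesssim\eps^{-1/4}\|\hat Lh\|_* .
\end{equation}
From \eqref{error} we have $\|E\|_*\lesssim\eps$. For small $h_1,h_2$, the form of $Q$ gives
\begin{equation}\label{quadratic}
\|Q(h_1)-Q(h_2)\|_*\lesssim\left(\eps+\|h_1\|+\|h_2\|\right)\|h_1-h_2\| .
\end{equation}
The contraction principle now gives $h$ with $\|h\|\lesssim\eps^{3/4}$ and
\begin{equation}\label{penalized}
\Phi_g(h)+\chi\rho^{-2}(1-P)h=0 .
\end{equation}
Elliptic bootstrapping gives $\|h\|_{C^k}\lesssim\eps^{3/4}$ for each $k$. Let $g'=g+h$.

We claim that $u=(1-P)h$ is $O(\eps^\infty)$ where $r\le2r_0$. First consider the slices with $r_0\le r\le4r_0$. They are nilmanifolds of bounded curvature and diameter $O(\eps^{1/2})$, so their first nonzero eigenvalue is $\gtrsim\eps^{-1}$ \cite{LY}. The components of $h$ in the invariant frame have bounded derivatives of every order. Applying powers of the slice Laplacian, we see that they differ from their slice averages by $O(\eps^m)$ in $L^2$ for every $m$. By interpolation they differ by $O(\eps^\infty)$. A tensor with constant components on the slices is fixed by $P$, so $u=O(\eps^\infty)$ in this region.

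Next, $E$ and $Q(Ph)$ are fixed by $P$, and $P$ commutes with $\hat L$. So \eqref{penalized} gives
\begin{equation*}
\hat Lu=-(1-P)\left(Q(h)-Q(Ph)\right)
\end{equation*}
where $r\le4r_0$. Let $\psi(r)$ be a cutoff function equal to $1$ for $r\le2r_0$ and to $0$ for $r\ge3r_0$. The right side is linear in $u$ with coefficients bounded as in \eqref{quadratic}, and all commutators with $\psi$ are $O(\eps^\infty)$. So \eqref{inverse} gives
\begin{equation*}
\|\psi u\|\lesssim\eps^{-1/4}\eps^{3/4}\|\psi u\|+O(\eps^m)
\end{equation*}
for every $m$. The claim follows by interpolation. Hence $\Phi_g(h)=O(\eps^\infty)$.

Finally, let $\xi=\mathcal B_gh$. Applying $\mathcal B_{g'}$ to $\Phi_g(h)$ gives $(\nabla^*\nabla-Ric_{g'})\xi=O(\eps^\infty)$. Since $|Ric_{g'}+6g'|\lesssim\eps^{3/4}\rho^{-2}$, pairing with $\xi$ and using \eqref{scalar} shows that $\|\xi\|_{L^2}=O(\eps^m)$ for every $m$. So $\xi=O(\eps^\infty)$, and the proposition follows.
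\end{proof}

The bound on $g'-g$ does not by itself determine $R_+$ near the bubble, where $\rho$ is about $\eps$. The next lemma recovers it from the Bianchi identity. On the cores, let $R_0$ be the endomorphism of $\Lambda^+$ equal to $0$ on $\omega_x$ and to $-3$ on $\omega_x^\perp$.

\begin{lemma}\label{Curvature}
On $\Omega=\{r\le\eps^{1/4}\}$ we have $R_+(g')=R_0+o(1)$. Outside these four regions, $R_+(g')=R_+(g)+o(1)$. Both estimates are uniform as $\eps\to0$.
\end{lemma}

\begin{proof}
The second statement holds because the two curvature tensors differ by $O(\eps^{3/4}\rho^{-2})$. Put $\Xi=R_+(g')-R_0$. By Proposition \ref{Model}(1), $m=\sup_{\partial\Omega}|\Xi|$ tends to zero.

For an Einstein metric, the Bianchi identity gives $\nabla^*\nabla R_+=R_+*R_+$, with no term involving $W_-$ \cite[16.73]{Besse}. For $g'$ this holds up to $O(\eps^\infty)$. For $g_\eps$ we have $R_+=0$ and $\nabla R_0=0$. On $\Omega$, the metric $g'$ is within $O(\eps^{1/2}\ell)$ of $g_\eps$ in $C^2$. So $|R_+|+|\nabla^2R_0|\lesssim\eps^{1/2}\ell\rho^{-2}$ there, and
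\begin{equation*}
|\nabla^*\nabla\Xi|\lesssim\eps^{1/2}\ell\,\rho^{-2}(1+|\Xi|).
\end{equation*}
Let $u=\max(|\Xi|-m,0)$, extended by zero outside $\Omega$. By Kato's inequality, $\nabla^*\nabla u\le C\eps^{1/2}\ell\rho^{-2}(1+u)$ weakly. Multiply by $u$, and use \eqref{HardyA} and \eqref{geometry}:
\begin{equation*}
\eps^{1/5}\|u/\rho\|_{L^2}^2\lesssim\eps^{1/2}\ell\left(\eps\ell^{1/2}\|u/\rho\|_{L^2}+\|u/\rho\|_{L^2}^2\right).
\end{equation*}
Thus $\|u/\rho\|_{L^2}\lesssim\eps^{13/10}\ell^{3/2}$. The mean value inequality on balls of radius comparable to $\rho$, with the volume bound in \eqref{geometry}, gives $\sup u\lesssim\eps^{3/10}\ell^2$.
\end{proof}

\begin{proposition}\label{Gap}
For the metric $g'$, every $\iota$-invariant $h$ satisfies $\int\langle Lh,h\rangle\gtrsim\int|h|^2$.
\end{proposition}

\begin{proof}
By \eqref{Weitz} we may assume that $h$ is trace-free. Let $\mathcal O$ be the complement of the regions $r\le r_0/2$, and let
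\begin{equation*}
\mathcal E=\int|d^\nabla h|^2+\int_{\mathcal O}|h|^2+\sum_{\text{cores}}\int_{\mathcal C}|h_\perp|^2 .
\end{equation*}
By Lemma \ref{Curvature}, Proposition \ref{Model} and \eqref{Weitz}, there is $c>0$ with
\begin{equation*}
\int\langle Lh,h\rangle\ge c\,\mathcal E-o(1)\int|h|^2 .
\end{equation*}
It remains to bound the component $\eta\otimes\omega_x$ on each core by $\mathcal E$.

Take $\delta=\frac12$, so that $w\asymp r+\eps$ and $w\rho^{-2}\gtrsim1$. By \eqref{close} and Proposition \ref{Improved}, $|\nabla\omega_x|\lesssim\rho+\eps^{3/4}/\rho$. Since $w\rho^{-2}\lesssim\ell/\eps$, it follows that $w|\nabla\omega_x|^2\lesssim1$. Taking the $\omega_x$ component of $d^\nabla h$, we get
\begin{equation*}
w|d\eta|^2\lesssim|d^\nabla h|^2+|h_\perp|^2 .
\end{equation*}
The case $h_\perp=0$ of \eqref{HardyB} is an estimate for ordinary anti-self-dual forms that are odd under $\iota$, and it persists for $g'$. Apply it to $\eta$, cut off between $r_0/2$ and $r_0$. This gives $\int_{\mathcal C}|\eta|^2\lesssim\mathcal E$.
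\end{proof}

\begin{proof}[Proof of Theorem \ref{Existence}]
The function $\rho$ and the volumes of balls of radius $\rho$ are bounded below by powers of $\eps$. So Proposition \ref{Gap} and the Schauder estimates show that $L_{g'}:C^{2,1/2}\to C^{0,1/2}$ is invertible on $\iota$-invariant tensors, with inverse bounded by a fixed power of $\eps^{-1}$. The quadratic terms of $\Phi_{g'}$ have coefficients bounded in the same way, while $\Phi_{g'}(0)=O(\eps^\infty)$.

The contraction principle gives a solution of $\Phi_{g'}(h)=0$, with $\|h\|_{C^{2,1/2}}=O(\eps^m)$ for every $m$. It is smooth by elliptic regularity, and $g''=g'+h$ has negative Ricci curvature. The 1-form $\xi=\mathcal B_{g'}h$ satisfies $(\nabla^*\nabla-Ric_{g''})\xi=0$, so it vanishes. Therefore $Ric_{g''}=-6g''$.
\end{proof}

\section{Seiberg-Witten Invariants of the Fillings}\label{SW}
The goal of this section is the following computation. The relevant chamber is specified in the proof.

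\begin{theorem}\label{SWFormula}
Let $\mu_a=p_ae_a+q_ad_a$ be slopes for which $\tilde N(\mu)$ is simply connected. Then some Seiberg-Witten invariant of $\tilde N(\mu)$ equals $\pm q_0q_1q_2q_3$.
\end{theorem}

\subsection{A symplectic form on the cusped manifold}
A real $(1,1)$-form whose Hermitian form has one positive and one negative eigenvalue is nondegenerate, and it induces the non-complex orientation. We call such a form indefinite.

Parametrize $\tilde D_a$ by $xe_a+yd_a$, with $x,y\in\R/2\pi\Z$. Let $\mathcal R_a$ be the complex reflection of order 3 fixing $V_a$. The map $\mathcal R_0$ cyclically permutes $e_1,e_2,e_3$, and the others are its conjugates by left multiplication by $e_a$. So each $\mathcal R_a$ is a signed permutation of the coordinates, and acts on $\tilde X$.

\begin{proposition}\label{Form}
There is a closed $(1,1)$-form $\omega$ on $\tilde X$, invariant under each $\mathcal R_a$, which is indefinite away from the eight circles $\{\cos y=0\}\subset\tilde D_a$. Along $\tilde D_a$, its tangential and normal components are nowhere vanishing multiples of $\cos y$. Moreover $\int_{\tilde D_a}\omega=0$.
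\end{proposition}

\begin{proof}
On $\R^4/2\pi\Z^4$ put
\begin{equation*}
C_a=\cos x_a,\qquad S=\sum_a(\sin x_a)e_a,\qquad s=\sum_aC_a .
\end{equation*}
Up to two local modifications, we take $\omega=dd^c\varphi$ with $\varphi=-F(s)$. Here $F$ is an odd function with $F'>0$, equal to $\arcsin(s/2)$ on most of the interval $(-2,2)$. Translation by $2\pi\zeta$ reverses $s$. We make $\varphi$ odd under this translation, so we only need to consider $s\ge0$.

For $v\in\mathbb H$, let $\Pi_v$ be $|v|^2$ times the projection onto the complex line through $v$, viewed as a Hermitian $2\times2$ matrix. With $\kappa=F''/F'$, the Levi form of $\varphi$ is a positive multiple of
\begin{equation*}
M-\kappa\Pi_S,\qquad\text{where } M=\sum_aC_a\Pi_{e_a}.
\end{equation*}
We have $\sum_a\Pi_{e_a}=2$, and $\tr\Pi_{e_a}\Pi_{e_b}=\frac13$ for $a\ne b$. So the eigenvalues $m_1\ge m_2$ of $M$ satisfy
\begin{equation}\label{eigen}
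m_1+m_2=s,\qquad 3m_1m_2=s^2-\sum_aC_a^2=s^2-4+|S|^2 .
\end{equation}
Moreover
\begin{equation}\label{det}
\det(M-\kappa\Pi_S)=m_1m_2-\kappa\langle(s-M)S,S\rangle .
\end{equation}

\emph{Step 1: the region $0\le s<2$.} Take $\kappa=\kappa_0(s)=s/(4-s^2)$, which corresponds to $F=\arcsin(s/2)$. Since $s-M\ge m_2$, equations \eqref{eigen} and \eqref{det} give
\begin{equation}\label{key}
\det(M-\kappa_0\Pi_S)\le m_2\left(m_1-\kappa_0|S|^2\right)=-m_2^2(1+3\kappa_0m_1)\le0 .
\end{equation}
We show that the determinant v[anishes only on the eight circles. Suppose that it vanishes at a point, so that $m_2=0$ there.

If $s=0$, then all $C_a=0$ and $S/2$ is a unit of $\Lambda$. Each $V_a$ contains six of the 24 units, so $S$ lies in some $V_a$. The point then lies on one of the circles.

If $s>0$, then $|S|^2=4-s^2$ and $(s-M)S=0$. So $M=s\Pi_z$ for the unit quaternion $z=S/|S|=\sum z_ae_a$. Let $R\in SO(3)$ be the rotation $v\mapsto zv\bar z$ of the imaginary quaternions, and let $\nu=R(1,1,1)$. Let $\epsilon_0,\dots,\epsilon_3$ be the vectors $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$, $(-1,-1,1)$. The standard formulas for $R$ and for the Hopf map give
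\begin{equation*}
4z_a^2=1+\sum_i\epsilon_{ai}R_{ii},\qquad \tr\Pi_z\Pi_{e_a}=\tfrac12+\tfrac16\,\epsilon_a\cdot\nu .
\end{equation*}
On the other hand $\tr M\Pi_{e_a}=\frac13(s+2C_a)$, so $4C_a=s(1+\epsilon_a\cdot\nu)$. Substitute these into $C_a^2+(4-s^2)z_a^2=1$. With $\{i,j,k\}=\{1,2,3\}$, we obtain
\begin{equation}\label{diagonal}
R_{ii}=-c\,(\nu_i+\nu_j\nu_k),\qquad c=\frac{s^2}{2(4-s^2)}>0 .
\end{equation}
The matrix $R-\operatorname{diag}(\nu)$ kills $(1,1,1)$. Expand its determinant, using \eqref{diagonal} and the fact that $R$ equals its cofactor matrix:
\begin{equation*}
0=1-\nu_1\nu_2\nu_3-\sum_i(\nu_i-\nu_j\nu_k)R_{ii}=(1-\nu_1\nu_2\nu_3)+c\Big(3-\sum_{j<k}\nu_j^2\nu_k^2\Big).
\end{equation*}
Since $|\nu|^2=3$, both terms on the right are nonnegative. So $\nu_1\nu_2\nu_3=1$, which forces $\nu=\epsilon_a$ for some $a$. Then $C_b=0$ for $b\neq a$ and $S\in V_a$. This says exactly that the point lies on $\tilde D_a$ and has $\cos y=0$.

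\emph{Step 2: the remaining values of $s$.} By \eqref{eigen}, $M$ is positive definite on $\{s\ge2\}$, except at the four critical points $\pi e_a$. The only other zero of $S$ in this set is the origin. Near $\pi e_0$, write the displacement from this point as $\xi=(\xi_0,\xi')$. Then
\begin{equation*}
\det M=\xi_0^2-\tfrac13|\xi'|^2+O(|\xi|^4),\qquad \langle(s-M)S,S\rangle\ge2\xi_0^2+O(|\xi|^4),
\end{equation*}
so $\det(M-\Pi_S)<0$ in a punctured neighborhood. The other points $\pi e_a$ are equivalent to this one.

By compactness, there are $s_1<2$ and $\kappa_1\geq 1$ with the following property. At each point of $\{s\ge s_1,\ \det M\ge0\}$, other than the $\pi e_a$ and outside a small fixed ball about the origin, \eqref{det} is negative for all $\kappa\ge\kappa_1$. At points where $\det M<0$ we have $s<2$. There \eqref{det} is negative for all $\kappa\in[0,\kappa_0]$, by \eqref{key} and linearity in $\kappa$. Increase $s_1$ so that $s_1>1$ and $\kappa_0(s_1)>\kappa_1$. We choose $\kappa(s)$ smooth, with $\kappa=\kappa_0$ on $[0,s_1]$, with $\kappa\le\kappa_0$ on $[s_1,2)$, and with $\kappa\ge\kappa_1$ on $[s_1,4)$.

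Inside the small ball, modify $f=4-s$ so that it stays strictly convex and equals $|x|^2/2$ near the origin. Where this equality holds, the Levi form is indefinite exactly when $\kappa>1/f$. On the rest of the ball it is indefinite once $\kappa$ is large. So we can choose $\kappa$ to make it indefinite on the punctured ball, with $\kappa=1+1/f$ for small $f$. Up to a positive factor and a constant, $\varphi$ then equals $\log f-f$ plus a smooth function of $f$ that is $O(f^2)$. Hence $dd^c\varphi$ extends smoothly to the blow-up. It is positive along the exceptional curve and negative in the normal direction.

At $\pi e_a$ the Levi form has one positive and one zero eigenvalue. Subtracting from $\varphi$ a small multiple of $|\xi|^2$ times a cutoff function makes it indefinite there, and keeps it so nearby. Both modifications can be made invariant under signed permutations.

\emph{Step 3: the tori.} By $\mathcal R_a$-invariance, the Levi form is diagonal along $\tilde D_a$. Near the circles we have $|s|<s_1$, and $M$ has tangential and normal entries $\cos x+\cos y$ and $2\cos y$. The entries of $M-\kappa_0\Pi_S$ are therefore
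\begin{equation*}
-\frac{4(2+s\cos x)}{4-s^2}\cos y\qquad\text{and}\qquad2\cos y .
\end{equation*}
Elsewhere on $\tilde D_a$ both entries are nonzero, since $\omega$ is indefinite. Finally, translation by $2\pi\zeta$ preserves the oriented torus $\tilde D_a$ and reverses $\omega$, so the integral vanishes.
\end{proof}

\subsection{A symplectic filling}
The form $\omega$ degenerates only on the tori that are removed by the filling. For the slopes $d_a$, it can be extended.

\begin{proposition}\label{Symplectic}
The oriented manifold $Y=\tilde N(d_0,d_1,d_2,d_3)$ has a symplectic form. In each filling, the preimages of a core circle of the solid torus and of its nearby parallel copies in the direction $e_a$ are Lagrangian tori.
\end{proposition}

\begin{proof}
We work near $D=\tilde D_a$. The restriction $\omega_D$ vanishes transversely on two circles, and the two complementary annuli have opposite areas. So for a suitable constant $c_0$, the form $\omega_D-c_0\cos y\,dy\wedge dx$ has a primitive that vanishes along the circles. Moser's argument then applies. After an isotopy of the coordinates, we may assume that $\omega_D=c_0\cos y\,dy\wedge dx$. Below we omit pullback maps from the notation.

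Choose an $\mathcal R_a$-equivariant tubular neighborhood, with normal coordinate $z$ and angular connection form $\theta$. Write $\omega=\omega_D+d\lambda$ using the radial homotopy. In the Taylor expansion of $\lambda$ under dilations of $z$, the linear term has rotation frequencies $\pm1$ and the quadratic term has frequencies $0,\pm2$. Invariance under $\mathcal R_a$ leaves only frequency zero. So
\begin{equation*}
\lambda=|z|^2(b\,\theta+\lambda_0)+O(|z|^3),
\end{equation*}
where $b$ is a function and $\lambda_0$ is a 1-form on $D$, and the order is measured under dilations. The function $b$ is proportional to the normal component of $\omega$. After rescaling the norm $|z|$ and choosing the sign of $\theta$, we have $b=\cos y$.

Let $\delta>0$ be small, and put $|z|^2=\delta R$, $u=R\cos y$ and $v=R\sin y$. For $\frac12\le R\le2$,
\begin{equation}\label{expansion}
\omega=\omega_D+\delta\,d(u\theta)+d\lambda_\delta,\qquad \lambda_\delta=\delta R\lambda_0+O(\delta^{3/2}),
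\end{equation}
together with all derivatives. Regard $(u,v,x)$ as coordinates on the solid torus $B=\{R\le2\}$, whose meridian is $d_a$. Place the two fixed points of the filling $F\to B$ on the plane $u=0$, with $0<R<\frac14$. By \eqref{expansion}, the orientation is given by $\Theta=c_0\,dR\wedge dy\wedge dx\wedge\theta$.

Near a fixed point, identify $F$ with $\mathbb C^2$, respecting orientations, so that the quotient map is the hyperk\"ahler moment map. Extend $\theta$ over the free part of $F$ so that it is the standard connection in these charts. Let $\omega_u$ be the flat K\"ahler form with moment map $u$. Then $\omega_u-d(u\theta)$ is a closed form on a punctured ball in $B$. Since $u$ vanishes at the center, this form grows at most like the inverse distance. So it has no flux and is exact. Cutting off a primitive, we obtain a smooth closed form $\Omega$ on $F$. It equals $\omega_u$ near the fixed points and $d(u\theta)$ for $R\ge\frac12$, and it differs from $d(u\theta)$ by a form pulled back from the base.

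Choose a smooth function $k(R)$ with $k=R$ for $R\le\frac12$, with $k'>0$ for $R<1$, with $k=1$ for $R\ge1$, and with $1-k=o(k')$ as $R\nearrow1$. Let $\beta=c_0\,d(k\sin y)\wedge dx$. This is a closed form on $B$, equal to $\omega_D$ for $R\ge1$, and
\begin{equation}\label{positive}
\beta\wedge\Omega=\beta\wedge du\wedge\theta=\left(k\cos^2y+Rk'\sin^2y\right)\Theta .
\end{equation}
Let $\chi(R)$ vanish for $R\le\frac12$ and equal $1$ for $R\ge\frac34$. The closed form
\begin{equation*}
\omega'=\beta+\delta\,\Omega+d(\chi\lambda_\delta)
\end{equation*}
agrees with $\omega$ for $R\ge1$. We check that $\omega'^2>0$ for small $\delta$, using that the product of two 2-forms pulled back from $B$ is zero.

Near the fixed points, $\omega'^2=2\delta\,\beta\wedge\Omega+\delta^2\omega_u^2>0$. Elsewhere $\omega'^2=2\delta\,\beta\wedge\Omega+O(\delta^{3/2})$. By \eqref{positive}, this is positive where $\cos^2y\ge\frac12$, and also where $R\le R_1$ for any fixed $R_1<1$. In the remaining region we have $\omega'=\omega+(\beta-\omega_D)$, with $|\beta-\omega_D|\le Ck'$. Therefore
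\begin{equation*}
\omega'^2=\omega^2+2\delta\left((k-1)\cos^2y+Rk'\sin^2y\right)\Theta+O(\delta^{3/2}k').
\end{equation*}
Since $\sin^2y\ge\frac12$ there, this is at least $\omega^2>0$ when $R_1$ is close to $1$ and $\delta$ is small.

Finally, $\omega'$ is the sum of $\delta\,du\wedge\theta$ and a pulled back form near $R=0$. So it vanishes on the preimage of each circle on which $u$ and $v$ are small constants.
\end{proof}

\subsection{The product formula}
We recall three standard results. When $b_+=1$, an orientation of the positive line in $H^2$ distinguishes two chambers, and the statements refer to one of them.
\begin{enumerate}
\item (Taubes \cite{Taubes94,Taubes95}.) Let $(Y,\omega)$ be closed and symplectic, with canonical $spin^c$ structure $\mathfrak s_\omega$. In the chamber of Taubes' large perturbation, $SW(\mathfrak s_\omega)=\pm1$. Also $SW(\mathfrak s_\omega+e)=0$ for every nonzero $e\in H^2(Y;\Z)$ with $e\cdot[\omega]=0$.
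\item (Luttinger surgery \cite{ADK}.) Let $m$ be the meridian of a Lagrangian torus, and $l$ the Lagrangian push-off of a simple closed curve on it. Surgery with slope $m+pl$ gives a symplectic manifold. The form is unchanged outside a neighborhood of the torus, and the new core torus is Lagrangian.
\item (Morgan-Mrowka-Szab\'o \cite{MMS}; see also \cite{Szabo,FPS} for $b_+=1$.) Let $Z$ be compact and oriented, with $\partial Z=T^3$ and $b_+(Z)\ge1$. Let $\mathfrak s$ be a $spin^c$ structure on $Z$ whose determinant is trivial on $\partial Z$. Fill $Z$ with $T^2\times D^2$ along a primitive slope in $H_1(T^3)$, and sum the invariants of the extensions of $\mathfrak s$ having formal dimension zero. With compatible homology orientations, and with chambers determined by an orientation of the positive part of $H^2(Z,\partial Z)$, this sum is a linear function of the slope.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{SWFormula}]
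Let $Y^\circ$ be the complement in $Y$ of small neighborhoods of the four Lagrangian tori of Proposition \ref{Symplectic}. The meridian $m_a$ of the $a$-th torus projects to $d_a$, and there is a Lagrangian push-off $l_a$ that projects to $e_a$. The circle action extends freely over the surgery with slope $q_am_a+p_al_a$. The quotient is a solid torus with meridian $p_ae_a+q_ad_a$. So by Section \ref{Fillings}, these four surgeries produce $\tilde N(\mu)$.

The symplectic class of $Y$ vanishes on the tori, so its Poincar\'e dual comes from a class in $H_2(Y^\circ;\R)$ of positive square. We use this class to fix the chamber of each surgered manifold with $b_+=1$, taking Taubes' chamber on $Y$. It pairs positively with the symplectic form of any Luttinger surgery, so it selects Taubes' chamber there too.

For arbitrary slopes, let $\mathcal S(\mu)$ be the sum of the invariants of those $spin^c$ structures on $\tilde N(\mu)$ that agree on $Y^\circ$ with the canonical one of $Y$. The sum is finite, since the core tori are torsion classes when $b_+=1$. By (3), $|\mathcal S|$ is the absolute value of a linear function of each pair $(p_a,q_a)$ when the other three are held fixed.

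Suppose that all $q_a=1$. By (2), $\tilde N(\mu)$ is then symplectic. The $spin^c$ structures in the sum differ from its canonical one by duals of combinations of Lagrangian tori. So (1) gives $|\mathcal S|=1$, whatever the integers $p_a$ are.

A linear function of $(p,q)$ whose absolute value is constant on the line $q=1$ is a multiple of $q$. Applying this to the four pairs in turn gives $|\mathcal S(\mu)|=|q_0q_1q_2q_3|$ for all slopes. If $\tilde N(\mu)$ is simply connected, then $b_+=1$ and the core tori are null-homologous. The sum then has a single term.
\end{proof}

We can now assemble the main results.

\begin{proof}[Proof of Theorem \ref{Main}]
The homeomorphism type is given by Lemma \ref{Topology}. The slopes \eqref{slopes} have lengths $(p_a^2+3q_a^2)^{1/2}\asymp n$. So for large $n$, Theorem \ref{Existence} gives an Einstein metric on $N(\mu)$, and it lifts to the double cover $M_n$. Theorem \ref{SWFormula} gives the invariant $\pm n^2(4n+1)$.

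On a fixed simply connected manifold with $b_+=1$, only finitely many invariants are nonzero for a given generic metric and perturbation. Crossing a wall changes an invariant by $\pm1$. So the supremum of $|SW|$ over all $spin^c$ structures and both chambers is finite, and it is a diffeomorphism invariant. It is unbounded along the sequence $M_n$, so a subsequence is pairwise non-diffeomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Definite}]
For the slopes \eqref{slopes}, the manifolds $N(\mu)$ have $\pi_1=\Z/2$, $\chi=5$ and $\sigma=-3$. So their intersection form is $3\langle-1\rangle$, and their universal covers $M_n$ are not spin. By the classification of Hambleton-Kreck \cite{HK}, smooth manifolds with these invariants are all homeomorphic. They are Einstein for large $n$, and their universal covers fall into infinitely many diffeomorphism types.
\end{proof}

\begin{thebibliography}{99}
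\small
\bibitem{Anderson06} M. Anderson, Dehn filling and Einstein metrics in higher dimensions, J. Differential Geom. 73 (2006).
\bibitem{ADK} D. Auroux, S. Donaldson, L. Katzarkov, Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves, Math. Ann. 326 (2003).
\bibitem{Bamler} R. Bamler, Construction of Einstein metrics by generalized Dehn filling, J. Eur. Math. Soc. 14 (2012).
\bibitem{Besse} A. Besse, \emph{Einstein Manifolds}, Springer, 1987.
\bibitem{Biquard97} O. Biquard, M\'etriques d'Einstein \`a cusps et \'equations de Seiberg-Witten, J. Reine Angew. Math. 490 (1997).
\bibitem{Biquard13} O. Biquard, D\'esingularisation de m\'etriques d'Einstein. I, Invent. Math. 192 (2013).
\bibitem{BO} O. Biquard, T. Ozuch, Instability of conformally K\"ahler, Einstein metrics, arXiv:2310.10109.
\bibitem{BK} V. Braungardt, D. Kotschick, Einstein metrics and the number of smooth structures on a four-manifold, Topology 44 (2005).
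\bibitem{CF} R. Coifman, C. Fefferman, Weighted norm inequalities for maximal functions and singular integrals, Studia Math. 51 (1974).
\bibitem{DG} L. Di Cerbo, M. Golla, On the impossibility of four-dimensional complex-hyperbolic Einstein Dehn filling, arXiv:2111.12667.
\bibitem{FKS} J. Fine, K. Krasnov, M. Singer, Local rigidity of Einstein 4-manifolds satisfying a chiral curvature condition, Math. Ann. 379 (2021).
\bibitem{FP} J. Fine, B. Premoselli, Examples of compact Einstein four-manifolds with negative curvature, J. Amer. Math. Soc. 33 (2020).
\bibitem{FPS} R. Fintushel, B. D. Park, R. Stern, Reverse engineering small 4-manifolds, Algebr. Geom. Topol. 7 (2007).
\bibitem{FS} R. Fintushel, R. Stern, Double node neighborhoods and families of simply connected 4-manifolds with $b^+=1$, J. Amer. Math. Soc. 19 (2006).
\bibitem{Freedman} M. Freedman, The topology of four-dimensional manifolds, J. Differential Geom. 17 (1982).
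\bibitem{FHJ} X. Fu, H.-J. Hein, X. Jiang, A continuous cusp closing process for negative K\"ahler-Einstein metrics, preprint (2024).
\bibitem{GW} M. Gross, P. Wilson, Large complex structure limits of K3 surfaces, J. Differential Geom. 55 (2000).
\bibitem{HK} I. Hambleton, M. Kreck, Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds, J. Reine Angew. Math. 444 (1993).
\bibitem{Hirzebruch} F. Hirzebruch, Chern numbers of algebraic surfaces: an example, Math. Ann. 266 (1984).
\bibitem{Hitchin} N. Hitchin, $L^2$-cohomology of hyperk\"ahler quotients, Comm. Math. Phys. 211 (2000).
\bibitem{Holzapfel} R.-P. Holzapfel, Chern numbers of algebraic surfaces: Hirzebruch's examples are Picard modular surfaces, Math. Nachr. 126 (1986).
\bibitem{Kotschick98} D. Kotschick, Einstein metrics and smooth structures, Geom. Topol. 2 (1998).
\bibitem{LeBrun96} C. LeBrun, Four-manifolds without Einstein metrics, Math. Res. Lett. 3 (1996).
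\bibitem{LiSun} M. Li, S. Sun, Compact toric Einstein four-manifolds, arXiv:2610.10425.
\bibitem{LY} P. Li, S.-T. Yau, Estimates of eigenvalues of a compact Riemannian manifold, Proc. Sympos. Pure Math. 36 (1980).
\bibitem{LM} F. Lin, B. Martelli, Symplectic four-manifolds and hyperbolic $\pi$-orbifolds, arXiv:2610.15698.
\bibitem{MMS} J. Morgan, T. Mrowka, Z. Szab\'o, Product formulas along $T^3$ for Seiberg-Witten invariants, Math. Res. Lett. 4 (1997).
\bibitem{OV} H. Ooguri, C. Vafa, Summing up Dirichlet instantons, Phys. Rev. Lett. 77 (1996).
\bibitem{Ozuch} T. Ozuch, Positive Einstein metrics on infinitely many four-manifolds, arXiv:2610.08052.
\bibitem{Park} J. Park, Simply connected symplectic 4-manifolds with $b_2^+=1$ and $c_1^2=2$, Invent. Math. 159 (2005).
\bibitem{RS} R. R\u{a}sdeaconu, I. \c{S}uvaina, Smooth structures and Einstein metrics on $\CP\#5,6,7\CPb$, Math. Proc. Cambridge Philos. Soc. 147 (2009).
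\bibitem{Szabo} Z. Szab\'o, Exotic 4-manifolds with $b_2^+=1$, Math. Res. Lett. 3 (1996).
\bibitem{Taubes94} C. Taubes, The Seiberg-Witten invariants and symplectic forms, Math. Res. Lett. 1 (1994).
\bibitem{Taubes95} C. Taubes, More constraints on symplectic forms from Seiberg-Witten invariants, Math. Res. Lett. 2 (1995).
\bibitem{Xu} A. Xu, Seiberg-Witten equations and Einstein metrics on finite volume 4-manifolds with asymptotically hyperbolic ends, arXiv:2402.10366.
\end{thebibliography}

\end{document}
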